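\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\abs}[1]{\left\vert{#1}\right\vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We study the gradient flow of Ginzburg-Landau type energies whose potential vanishes nondegenerately on an arbitrary compact manifold, together with its limit case, the harmonic map heat flow, in all dimensions $n\geq 3$. Unlike minimizers, solutions may concentrate energy on a set of codimension two. We prove that this energy is entirely carried by bubbles: the density of the defect measure is almost everywhere a finite sum of energies of harmonic spheres. In particular the harmonic map heat flow satisfies the energy identity at its first singular time, for every target. Such identities were known on surfaces, for sphere targets, and for time-independent solutions. The main new tool is a Pohozaev inequality centered along a Lipschitz graph, whose error terms are summed over all scales by Plancherel's theorem.
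\end{abstract}

\title[Energy identity for singularly perturbed flows]{On the energy identity for gradient flows of singular perturbation functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{s:intro}

This article deals with the loss of energy, as $\e\to0$, along the gradient flow of
\begin{equation}\label{E}
E_\e(u)=\int_\Omega e_\e(u),\qquad e_\e(u)=\frac12\abs{\nabla u}^2+\frac1{\e^2}f(u).
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\geq3$, and $f\colon\R^k\to[0,\infty)$ is a smooth potential about which we suppose only the following.
\begin{itemize}
\item[(H1)] The set $\cN=\{f=0\}$ is a smooth compact submanifold of $\R^k$.
\item[(H2)] For $z\in\cN$, the Hessian $\nabla^2f(z)$ is positive definite on $(T_z\cN)^\perp$.
\end{itemize}
Minimizers with fixed $\cN$-valued boundary data lose no energy in the limit. For this class of potentials, under mild conditions at infinity, Contreras, Lamy and Rodiac \cite{CLR} proved that they also converge locally uniformly away from the singular set of the limit. Without minimality, part of the energy can concentrate on a set of codimension two. Our goal is to determine exactly how much.

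We consider smooth solutions of
\begin{equation}\label{flow}
\begin{cases}
\partial_tu=\Delta u-\e^{-2}\nabla f(u)&\text{if }\e>0,\\
\partial_tu=\Delta u-II_{\cN}(u)[\nabla u,\nabla u],\quad u\in\cN&\text{if }\e=0.
\end{cases}
\end{equation}
The second line is the harmonic map heat flow, for which we set $e_0(u)=\frac12\abs{\nabla u}^2$. Let $u_j$ solve \eqref{flow} in $\Omega\times(0,t_*)$, $t_*<\infty$, with parameters $\e_j\geq0$ tending to $0$, and assume that
\begin{equation}\label{bounds}
\abs{u_j}\leq M,\qquad E_{\e_j}(u_j(t))\leq M\quad\text{for all }t\in(0,t_*).
\end{equation}

\begin{rem}
Suppose that $\nabla f(z)\cdot z\geq0$ for large $\abs z$. Then \eqref{bounds} holds for the Cauchy-Dirichlet problem with time-independent boundary values, as soon as the initial data are bounded in $L^\infty$ and in energy. The constant sequence is allowed when $\e_j=0$, and so are time-independent solutions.
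\end{rem}

Soft arguments, recalled in Section~\ref{s:proof}, provide a subsequence along which $u_j\to u_\star$ in $L^2_{loc}$ and
\begin{equation}\label{soft}
e_{\e_j}(u_j(t))\,dp\rightharpoonup\mu_t\quad\text{for every }t\in(0,t_*).
\end{equation}
The left limits $\mu_t^-=\lim_{s\uparrow t}\mu_s$ and $u_\star(t)=\lim_{s\uparrow t}u_\star(s)$ exist for every $t\in(0,t_*]$, and $\mu_t^-=\mu_t$ for all but countably many $t$. By a \emph{harmonic sphere} we mean a nonconstant smooth harmonic map $\omega\colon\mathbb S^2=\R^2\cup\{\infty\}\to\cN$. Its energy is $E(\omega)=\frac12\int_{\R^2}\abs{\nabla\omega}^2$.

\begin{thm}\label{thm:main}
Assume \emph{(H1)}, \emph{(H2)}, \eqref{bounds} and \eqref{soft}. For every $t_0\in(0,t_*]$ there is a relatively closed, countably $(n-2)$-rectifiable set $\Sigma\subset\Omega$, of locally finite $\cH^{n-2}$ measure, with the following properties.
\begin{itemize}
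\item[(i)] If $p\in\Omega\setminus\Sigma$, then $u_j$ and $\nabla u_j$ converge uniformly in $B_r(p)\times(t_0-r^2,t_0)$ for some $r>0$.
\item[(ii)] It holds $\mu^-_{t_0}=\frac12\abs{\nabla u_\star(t_0)}^2dp+\theta\,\cH^{n-2}\llcorner\Sigma$ for some positive function $\theta$.
\item[(iii)] For $\cH^{n-2}$-almost every $p\in\Sigma$ there are finitely many harmonic spheres $\omega_1,\dots,\omega_N$ such that
\begin{equation}\label{identity}
\theta(p)=\sum_{i=1}^NE(\omega_i).
\end{equation}
\end{itemize}
The $\omega_i$ are distinct bubbles of $(u_j)$ at $(p,t_0)$. More precisely, along a subsequence there are times $t_j\to t_0$, points $p_j^i\to p$ and scales $\lambda_j^i\to0$ such that $u_j(p_j^i+\lambda^i_j\,\cdot\,,t_j)\to\omega_i$ in $C^1_{loc}$ on the plane normal to $\Sigma$ at $p$, minus a finite set, and
\[
\frac{\vert p_j^i-p_j^{i'}\vert+\lambda_j^i+\lambda_j^{i'}}{\min(\lambda_j^i,\lambda_j^{i'})}\longrightarrow\infty\qquad\text{for }i\neq i'.
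\]
\end{thm}

Taking $u_j=u$, $\e_j=0$ and $t_0=t_*$ we obtain the energy identity at a singular time.

\begin{cor}\label{cor:flow}
Let $u\colon\Omega\times(0,t_*)\to\cN$ be a smooth harmonic map heat flow of bounded energy, with values in any closed Riemannian manifold. Then
\[
\tfrac12\abs{\nabla u(t)}^2dp\rightharpoonup\tfrac12\abs{\nabla u(t_*)}^2dp+\theta\,\cH^{n-2}\llcorner\Sigma\qquad\text{as }t\uparrow t_*,
\]
where $\Sigma$ is countably $(n-2)$-rectifiable and $\theta$ is given almost everywhere by \eqref{identity}.
\end{cor}

Theorem~\ref{thm:main} covers the Landau-de Gennes theory of nematic liquid crystals, which is the motivating example of \cite{CLR}. There $\cN=\{s_*(\mathbf n\otimes\mathbf n-\frac13I)\colon\mathbf n\in\mathbb S^2\}$. Harmonic spheres lift to $\mathbb S^2$ and their energies are multiples of $8\pi s_*^2$. In three dimensions, a bounded energy relaxation can therefore concentrate only on curves, and the energy per unit length is an integer multiple of $8\pi s_*^2$.

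On surfaces, the energy identity for the heat flow goes back to Qing \cite{Q}, Ding and Tian \cite{DT} and Wang \cite{W}; see also \cite{P}. In higher dimensions, partial regularity for \eqref{flow} is due to Struwe \cite{S} and Chen and Struwe \cite{CS}. Rectifiability of the defect measure was proved by Lin \cite{L} for stationary harmonic maps, and by Lin and Wang \cite{LW3} for flows at almost every time. When $\cN$ is a round sphere, the energy identity was obtained by Lin and Rivi\`ere \cite{LR} and Lin and Wang \cite{LW2,LW3}, with the help of conservation laws that general targets do not have. For general targets it was established by Naber and Valtorta \cite{NV} for stationary harmonic maps. Li \cite{Li} extended their method to critical points of \eqref{E} when $f$ is the squared distance near $\cN$. For minimizers, the results of \cite{CLR} have been developed in other directions, namely anisotropic energies \cite{CL} and logarithmically large energies \cite{CFW}.

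To our knowledge, \eqref{identity} is new for flows into general targets in every dimension $n\geq3$. Parts (i) and (ii) follow known lines and are included because we need them for general potentials and at every time. The proof does not use \cite{NV} or \cite{Li}. It gives a short new argument for their identities in the case of smooth time-independent solutions.

Let us describe the strategy. After a blow-up, the energy concentrates on a plane of codimension two. As in \cite{LR}, we restrict the maps to well chosen two-dimensional normal slices, where they decompose into bubbles and necks. The necks are asymptotically radial, and the whole difficulty is to show that they carry no radial energy. On a surface this follows from Pohozaev's identity. On a slice the errors in that identity are small at each scale, but the number of scales is unbounded. We get around this with two ingredients:
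\begin{itemize}
\item a Pohozaev inequality, integrated over all slices and all scales, whose center may move along any graph with a small Lipschitz constant;
\item a selection lemma, which produces such a graph through prescribed bubbles on a set of slices whose measure does not depend on the Lipschitz constant.
\end{itemize}
The idea of testing stationarity with vector fields adapted to a different submanifold at each scale comes from \cite{NV}. Their submanifolds are best approximations of the energy, and require a delicate analysis. Ours are mollifications of a single Lipschitz graph, so that their curvatures obey a small square function estimate of the type in \cite{D}. The only term which is not summable over scales has a favorable sign. The selection lemma is a randomized relative of the coding argument of Jones \cite{J}.

We do not prove that the images of the necks have vanishing length, and we do not treat concentration on $\partial\Omega$.

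Section~\ref{s:estim} contains the basic estimates for \eqref{flow} and Section~\ref{s:poho} the Pohozaev inequality. In Section~\ref{s:flat} we prove \eqref{identity} when the energy concentrates on a plane. Section~\ref{s:proof} reduces Theorem~\ref{thm:main} to that case.

\section{Monotonicity formula and small energy estimate}\label{s:estim}

From now on a \emph{solution} is a smooth solution of \eqref{flow} with $\abs u\leq M$. Unless otherwise stated, constants depend only on $n$, $f$ and $M$. We write $e=e_\e(u)$ and
\[
V=\e^{-2}f(u),\quad F=\e^{-2}\nabla f(u)\quad\text{if }\e>0.
\]
If $\e=0$ we put $V=0$ and $F=II_\cN(u)[\nabla u,\nabla u]$. In both cases $\partial_tu=\Delta u-F$, and $u(p_0+sp,t_0+s^2t)$ is a solution with parameter $\e/s$. We use the cylinders
\[
Q_r(p,t)=B_r(p)\times(t-r^2,t),\qquad P_r(p,t)=B_r(p)\times(t-r^2,t+r^2),
\]
and denote by $K_s$ the Euclidean heat kernel at time $s$. With $m=n-2$, points are also written $p=(x,y)\in\R^2\times\R^m$. Balls of $\R^2$ and of $\R^m$ are denoted by $D_r$ and $B'_r$.

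The stress-energy tensor $T_{\alpha\beta}=e\,\delta_{\alpha\beta}-\partial_\alpha u\cdot\partial_\beta u$ and the energy density satisfy
\begin{equation}\label{cons}
\dv T=-\partial_tu\cdot\nabla u,\qquad\partial_te=\dv(\partial_tu\cdot\nabla u)-\abs{\partial_tu}^2 .
\end{equation}
For every orthogonal projection $\Pi$ of rank two we have
\begin{equation}\label{sign}
T:\Pi=\abs{\nabla u\,(I-\Pi)}^2+2V\geq0.
\end{equation}
The first two lemmas are those of \cite{S,CS}. We check that they hold for our potentials.

\begin{lem}\label{lem:monot}
Let $u$ be a solution near $\overline{Q_r(p_0,t_0)}$ and let $t_1\geq t_0$. Let $\phi(p)=\phi_0((p-p_0)/r)$, where $\phi_0\in C_c^\infty(B_1;[0,1])$ is fixed and equals $1$ in $B_{1/2}$. Then for $t_0-r^2<t<t_0$,
\begin{equation}\label{monot}
\frac d{dt}\Big[(t_1-t)\int\phi^2K_{t_1-t}(p-p_0)\,e\,dp\Big]\leq Cr^{-n}\int_{B_r(p_0)}e(t).
\end{equation}
In particular
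\begin{equation}\label{morrey}
s^{2-n}\int_{B_s(p_0)}e(t_0)\leq Cr^{-n}\int_{Q_r(p_0,t_0)}e\qquad\text{for }s\leq r/2.
\end{equation}
\end{lem}

\begin{proof}
Put $\psi_0=(t_1-t)K_{t_1-t}(p-p_0)$ and $\psi=\phi^2\psi_0$. Using both identities \eqref{cons} and completing the square, we find
\[
\frac d{dt}\int e\psi\leq\int e\,\partial_t\psi+T:\nabla^2\psi+\frac{\abs{(\nabla\psi\cdot\nabla)u}^2}{\psi}.
\]
The terms without derivatives of $\phi$ add up to $-\phi^2VK_{t_1-t}\leq0$. The others are supported where $\abs{p-p_0}\geq r/2$, and are bounded by $Ce(r^{-2}\psi_0+r^{-1}\abs{\nabla\psi_0})\leq Cr^{-n}e$. This proves \eqref{monot}. For \eqref{morrey}, take $t_1=t_0+s^2$, integrate from $t$ to $t_0$, and average over $t\in(t_0-r^2,t_0-r^2/2)$.
\end{proof}

\begin{lem}\label{lem:small}
There is $\eta_0>0$ such that, for any solution near $\overline{Q_r(p,t)}$:
\begin{itemize}
\item[(i)] if $r^{-n}\int_{Q_r(p,t)}e\leq\eta_0$, then $e(p,t)\leq Cr^{-n-2}\int_{Q_r(p,t)}e$;
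\item[(ii)] if $e\leq r^{-2}$ in $Q_r(p,t)$, then $\abs{F(p,t)}\leq Cr^{-2}$ and $V(p,t)\leq C\e^2r^{-4}$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $r=1$ and $(p,t)=0$. By (H2) and Taylor's formula, as in \cite[Section~3]{CLR}, the quantities $\sqrt f$, $\abs{\nabla f}$ and $\dist(\cdot,\cN)$ are comparable near $\cN$, and $\nabla^2f\geq-C\dist(\cdot,\cN)$ there. In the rest of $\{\abs z\leq M\}$, $f$ is bounded below. Hence for $\e>0$
\begin{equation}\label{hess}
\e^{-2}\nabla^2f(u)v\cdot v\geq-C(\abs F+V)\abs v^2\qquad\text{for all }v\in\R^k .
\end{equation}
With $A=\e^{-2}\sum_\alpha\nabla^2f(u)\partial_\alpha u\cdot\partial_\alpha u$ we have $(\partial_t-\Delta)V=-\abs F^2-A$ and $(\partial_t-\Delta)\frac12\abs{\nabla u}^2\leq-A$. Therefore
\begin{equation}\label{bochner}
(\partial_t-\Delta)V\leq-\tfrac12\abs F^2+Ce^2,\qquad(\partial_t-\Delta)e\leq Ce^2 .
\end{equation}
For $\e=0$ the second inequality is Bochner's.

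To prove (i), let $d$ be the parabolic distance to the parabolic boundary of $Q_{1/2}$. Choose a maximum point of $d^2e$ in $\overline{Q_{1/2}}$, where $d=d_0$ and $e=e_1$. Let $Q$ be the backward cylinder with vertex at this point and radius $s=\min(d_0/2,e_1^{-1/2})$. In $Q$ it holds $e\leq4e_1$, so that $(\partial_t-\Delta)e\leq Cs^{-2}e$. The mean value inequality and \eqref{morrey} give $s^2e_1\leq Cs^{-n}\int_Qe\leq C\int_{Q_1}e$. For small $\eta_0$ this forces $s=d_0/2$, and (i) follows.

Part (ii) is clear if $\e=0$ or if $\e$ is bounded below. For small $\e>0$, $u$ is close to $\cN$ and \eqref{bochner} gives $(\partial_t-\Delta)V+c\e^{-2}V\leq C$, while $V\leq1$. Comparison with $C\e^2+\exp(\kappa(\abs p^2-t-1)/\e)$, for a small $\kappa>0$, yields $V(0)\leq C\e^2$. Finally $\abs F\leq C\sqrt V/\e$.
\end{proof}

By (ii) and parabolic regularity, a bound on $e$ in a cylinder gives H\"older bounds on $u$ and $\nabla u$ in smaller cylinders, up to the top and uniformly in $\e$.

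For a solution in $P_{20}$ and $(p,t)\in P_{18}$ we define the \emph{regularity scale}
\[
\rho(p,t)=\sup\{s\in(0,1]\colon e\leq s^{-2}\text{ in }P_s(p,t)\}.
\]
It is positive, and $1$-Lipschitz for the distance $\max(\abs{p-p'},\abs{t-t'}^{1/2})$.

\begin{lem}\label{lem:whitney}
Every solution in $P_{20}$ satisfies $\int_{P_{10}}\rho^2\abs{\nabla\nabla_yu}^2\leq C\int_{P_{12}}\abs{\nabla_yu}^2$.
\end{lem}

\begin{proof}
Let $v=\nabla_yu$ and $r=\rho(p,t)$. We claim that
\[
(\partial_t-\Delta)\abs v^2+\abs{\nabla v}^2\leq Cr^{-2}\abs v^2\quad\text{in }P_{r/2}(p,t).
\]
For $\e>0$ this follows from the differentiated equation, \eqref{hess} and Lemma~\ref{lem:small}(ii). For $\e=0$ it follows from $\abs{\nabla_yF}\leq C(\abs{\nabla u}^2\abs v+\abs{\nabla u}\abs{\nabla v})$. Testing with a cutoff gives $\int_{P_{r/4}(p,t)}\rho^2\abs{\nabla v}^2\leq C\int_{P_{r/2}(p,t)}\abs v^2$. Since $\rho$ is $1$-Lipschitz, $P_{10}$ can be covered by cylinders $P_{r/4}(p,t)$ whose doubles have bounded overlap.
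\end{proof}

\section{Pohozaev inequality along a Lipschitz graph}\label{s:poho}

In this section time is frozen. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix $\psi\in C_c^\infty(B_2';[0,1])$ with $\psi=1$ on $B'_1$.

\begin{prop}\label{prop:poho}
There are $\eta_*>0$ and $C$, depending only on $n$, with the following property. Let $u$ be a solution which, at the time considered, is defined in $B_6$ and satisfies
\begin{equation}\label{upper}
\int_{B_s(p)}e\leq\Lambda s^{n-2}\qquad\text{for }p\in D_1\times B_2',\ s\leq1 .
\end{equation}
Let $0<\eta\leq\eta_*$ and let $c\colon\R^m\to\R^2$ be $\eta$-Lipschitz and supported in $B'_3$. Put $\xi=x-c(y)$ and $\hat\xi=\xi/\abs\xi$. Then
\begin{equation}\label{poho}
\int\psi(y)\,\chi\Big(\frac{\abs\xi}\eta\Big)\Big(\vert(\hat\xi\cdot\nabla_x)u\vert^2-e\Big)dp\leq C\eta\Big(\Lambda+\int_{D_1\times B'_2}\abs{\partial_tu}^2\Big).
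\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1.} \textit{One vector field for each scale.}

For $r>0$ let $c_r=K_{r^2}*c$, the convolution being taken in $\R^m$. Then $\abs{\nabla c_r}\leq C\eta$ and $\abs{c_r-c}\leq C\eta r$, which is at most $r/2$ if $\eta_*$ is small. Plancherel's theorem gives
\begin{equation}\label{plancherel}
\int_0^\infty\!\!\int_{\R^m}r^2\abs{\nabla^2c_r}^2dy\,\frac{dr}r=\frac14\int_{\R^m}\abs{\nabla c}^2\leq C\eta^2 .
\end{equation}
For $0<r\leq\eta$ set $w_r=x-c_r(y)$, and let $W=(I,-\nabla c_r)$ be its $2\times n$ Jacobian matrix. Define
\[
Z_r=W^T(WW^T)^{-1}w_r,\qquad X_r=\psi(y)\,\chi(\abs{w_r}/r)\,Z_r .
\]
The field $X_r$ is supported in the tube
\[
U_r=\{y\in B_2',\ \abs\xi\leq3r\}\subset D_1\times B'_2 .
\]
The point of this choice is that
\[
\nabla Z_r=\Pi_r+O\big(\abs{w_r}\abs{\nabla^2c_r}\big),
\]
where $\Pi_r=W^T(WW^T)^{-1}W$ is \emph{exactly} an orthogonal projection of rank two. By \eqref{sign} we can discard $T:\Pi_r$.

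Both $\chi'(\abs{w_r}/r)$ and $\chi'(\abs\xi/r)$ vanish outside $\{r/2\leq\abs\xi\leq3r\}$. On that set they differ by $O(\eta)$, and we have $\nabla\abs{w_r}=(\hat\xi,0)+O(\eta)$ and $Z_r=(\xi,0)+O(\eta r)$. Since $\abs T\leq Ce$, it follows that in $U_r$
\begin{align*}
T:\nabla X_r\geq{}&\psi\,\frac{\abs\xi}r\chi'\Big(\frac{\abs\xi}r\Big)\Big(e-\vert(\hat\xi\cdot\nabla_x)u\vert^2\Big)\\
&-Ce\Big(\eta\mathbf 1_{\{\abs\xi\geq r/2\}}+r+\abs{w_r}\abs{\nabla^2c_r}\Big).
\end{align*}
On the other hand \eqref{cons} gives $\int T:\nabla X_r\leq Cr\int_{U_r}\abs{\partial_tu}\abs{\nabla u}$.

We integrate over $r\in(0,\eta)$ with respect to $dr/r$. For $\xi\neq0$ we have
\[
\int_0^\eta\frac{\abs\xi}r\chi'\Big(\frac{\abs\xi}r\Big)\frac{dr}r=-\chi\Big(\frac{\abs\xi}\eta\Big),\qquad\int_0^\infty\mathbf 1_{\{r/2\leq\abs\xi\leq3r\}}\frac{dr}r=\log6 .
\]
Moreover the energy in $D_1\times B'_2$ is at most $C\Lambda$. Hence the left-hand side of \eqref{poho} is bounded by its right-hand side plus $C(\mathcal A\mathcal B)^{1/2}$, where
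\[
\mathcal A=\int_0^\eta\!\!\int_{U_r}e\,r^2\abs{\nabla^2c_r}^2dp\,\frac{dr}r,\qquad\mathcal B=\int_0^\eta\!\!\int_{U_r}e\,\frac{\abs{w_r}^2}{r^2}\,dp\,\frac{dr}r .
\]

\textbf{Step 2.} \textit{It holds $\mathcal A\leq C\Lambda\eta^2$.}

The part of $U_r$ above a cube of side $r$ in $\R^m$ lies in a ball of radius $Cr$. By \eqref{upper} its energy is at most $C\Lambda r^m$. Summing over a grid of such cubes we get
\[
\int_{U_r}e(x,y)\,K_{r^2/2}(y-y')\,dx\,dy\leq C\Lambda\qquad\text{for all }y'\in\R^m .
\]
By Jensen's inequality, $\abs{\nabla^2c_r}^2\leq K_{r^2/2}*\vert\nabla^2c_{r/\sqrt2}\vert^2$. The claim now follows from Fubini's theorem and \eqref{plancherel}.

\textbf{Step 3.} \textit{It holds $\mathcal B\leq C\Lambda$.}

Fix a point of $U_\eta$ with $\xi\neq0$. It belongs to $U_r$ exactly when $r\geq r_0:=\abs\xi/3$. An integration by parts gives Hardy's inequality
\[
\int_{r_0}^\eta\frac{\abs{w_r}^2}{r^2}\frac{dr}r\leq\frac{\abs{w_{r_0}}^2}{r_0^2}+\int_{r_0}^\eta\abs{\partial_rw_r}^2\frac{dr}r .
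\]
Here $\abs{w_{r_0}}\leq4r_0$ and $\partial_rw_r=-2r\Delta c_r$. Multiplying by $e$ and integrating, we find $\mathcal B\leq C\Lambda+C\mathcal A$. Thus $(\mathcal A\mathcal B)^{1/2}\leq C\Lambda\eta$, which proves \eqref{poho}.
\end{proof}

\section{Concentration on a plane}\label{s:flat}

The aim of this section is the following special case of \eqref{identity}.

\begin{prop}\label{prop:flat}
Let $u_j$ be solutions in $P_{20}$ whose energy densities $e_j$ are bounded in $L^1(P_{20})$. Assume that for some $\theta>0$
\[
\int_{P_{20}}\abs{\partial_tu_j}^2\to0,\qquad e_j\,dp\,dt\rightharpoonup\theta\,\big(\cH^m\llcorner\{x=0\}\big)\otimes dt .
\]
Then $\theta=\sum_{i=1}^NE(\omega_i)$ for some harmonic spheres $\omega_i$. Along a subsequence, these arise as pairwise separated bubbles of the maps $u_j(\cdot,y_j,t_j)$, for suitable $y_j\in B'_2$ and $\abs{t_j}<1$.
\end{prop}

Bubbles and their separation are defined after Lemma~\ref{lem:blowup}. We keep the assumptions of the proposition throughout the section.

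We begin by selecting good slices. By \eqref{morrey}, the bound \eqref{upper} holds at all points of $P_{15}$, with $\Lambda$ independent of $j$. By Lemma~\ref{lem:small}(i), $e_j\to0$ locally uniformly in $P_{18}\cap\{x\neq0\}$. Consequently, along any sequence $(x_j,y_j,t_j)\in P_{10}$,
\begin{equation}\label{axis}
\rho_j(x_j,y_j,t_j)\to0\quad\text{if and only if}\quad x_j\to0 .
\end{equation}
Indeed $e_j$ cannot stay bounded near a point of $\{x=0\}$, because $\theta>0$.

Test the first identity in \eqref{cons} with the field $\varphi(p,t)\,(x,0)$, where $\varphi$ is a cutoff function. The term containing $\nabla\varphi$ is bounded by $C\abs xe_j$, so its integral tends to $0$. By \eqref{sign} we get $\abs{\nabla_yu_j}^2+V_j\to0$ in $L^1(P_{12})$. We write the equation as
\begin{equation}\label{sliceeq}
\Delta_xu_j=F_j+g_j,\qquad g_j=\partial_tu_j-\Delta_yu_j ,
\end{equation}
and set, for $(y,t)\in B'_4\times(-16,16)$,
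\[
H_j(y,t)=\int_{D_2}\Big(\abs{\nabla_yu_j}^2+\abs{\partial_tu_j}^2+V_j+\rho_j^2\abs{g_j}^2\Big)dx .
\]
We extend $H_j$ by zero. By Lemma~\ref{lem:whitney}, $H_j\to0$ in $L^1$. Let $\mathcal MH_j$ be its maximal function over the cylinders $B'_r(y)\times(t-r^2,t+r^2)$. By the weak $L^1$ estimate we can choose $t_j\in(-1,1)$ such that
\[
H_j(\cdot,t_j)\to0\text{ in }L^1,\qquad\mathcal MH_j(\cdot,t_j)\to0\text{ in measure on }B'_2 .
\]
\emph{When no time is displayed, functions are evaluated at $t_j$.}

Let $\theta_j(y)=\int_{D_1}e_j(x,y)\,dx$. We claim that
\begin{equation}\label{const}
\theta_j\to\theta\quad\text{in }L^1(B'_2).
\end{equation}
Up to a uniformly small error we may replace $\theta_j$ by $\int\chi(2\abs x)e_j\,dx$. By the second identity in \eqref{cons}, the time variation of $\int\varphi(p)e_j\,dp$ tends to $0$ for every test function $\varphi$. Hence $\theta_j\to\theta$ weakly. The first identity gives
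\begin{equation}\label{dye}
\partial_{y_\alpha}e_j=\dv(\partial_{y_\alpha}u_j\cdot\nabla u_j)-\partial_tu_j\cdot\partial_{y_\alpha}u_j .
\end{equation}
Therefore $\nabla\theta_j=\dv\Phi_j+\Psi_j$, with $\Phi_j,\Psi_j\to0$ in $L^1(B'_4)$. Allard's strong constancy lemma (\cite{A}; see also \cite[Lemma~2.1]{ADHR}) states that a bounded sequence of nonnegative $L^1$ functions with this property is precompact in $L^1_{loc}$. This proves \eqref{const}.

We now fix $\delta_j\to0$ so slowly that the set of \emph{good slices}
\[
G_j=\{y\in B'_2\colon\mathcal MH_j(y)\leq\delta_j,\ \abs{\theta_j(y)-\theta}\leq\delta_j\}
\]
satisfies $\abs{B'_2\setminus G_j}\to0$, and that $e_j\leq1$ in $(D_1\setminus D_{\delta_j})\times B'_2$. By continuity, $H_j\leq\delta_j$ on $G_j$.

We shall use the following facts from \cite{SU}. A harmonic map of finite energy from $\R^2$ minus a finite set into $\cN$ extends smoothly to $\mathbb S^2$. It is weakly conformal. If it is not constant, its energy is at least a positive constant depending only on $\cN$.

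\begin{lem}\label{lem:blowup}
Let $y_j\in G_j$, $x_j\to0$ and $s_j\to0^+$. Set
\[
\hat u_j(p,t)=u_j\big((x_j,y_j)+s_jp,\,t_j+s_j^2t\big).
\]
Let $\hat e_j$ be its energy density, and let $\hat\rho_j$ be $\rho_j/s_j$ in the new coordinates. Along a subsequence there are a finite set $S\subset\R^2$ and a map $\omega(x)$, either constant or a harmonic sphere, such that:
\begin{itemize}
\item[(i)] $\hat u_j\to\omega$, $\nabla\hat u_j\to\nabla\omega$ and $\hat e_j\to\frac12\abs{\nabla\omega}^2$ locally uniformly in $\{x\notin S\}\subset\R^{n+1}$;
\item[(ii)] $\hat\rho_j(x,0,0)\to0$ for every $x\in S$;
\item[(iii)] if $S\cap\overline{D_2}=\emptyset$ and $\hat\rho_j(0,y'_j,0)\leq1$ for some bounded sequence $y_j'$, then $\frac12\int_{D_2}\abs{\nabla\omega}^2\geq\eta_1$.
\end{itemize}
The constant $\eta_1>0$ depends only on $n$, $f$ and $M$.
\end{lem}

\begin{proof}
For fixed $R$ and large $j$, \eqref{upper} and the definition of $G_j$ give
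\[
\int_{P_R}\hat e_j\leq C\Lambda R^n,\qquad\int_{P_R}\abs{\nabla_y\hat u_j}^2+\abs{\partial_t\hat u_j}^2+\hat V_j\leq CR^n\delta_j .
\]
By \eqref{cons} and \eqref{dye}, $\partial_t\hat e_j$ and $\nabla_y\hat e_j$ tend to $0$ as distributions. Along a subsequence we thus have $\hat e_j\rightharpoonup\sigma\otimes dy\,dt$, for a measure $\sigma$ on $\R^2$ of mass at most $C\Lambda$.

Let $S$ be the set of atoms of $\sigma$. If $\sigma(\{x\})$ is smaller than a fixed constant, Lemma~\ref{lem:small}(i) bounds $\hat e_j$ near every point $(x,y,t)$, so that $x\notin S$. Hence $S$ is finite. Away from $S$, the maps $\hat u_j$ and their gradients converge locally uniformly, and the limit $\omega$ depends only on $x$ and has finite energy. If (ii) failed, $\hat e_j$ would be bounded near $(x,0,0)$ along a subsequence, and $x$ would not be an atom.

It remains to identify $\omega$. We may assume that the parameters $\hat\e_j$ of $\hat u_j$ either tend to $0$ or are bounded below. In the first case Lemma~\ref{lem:small}(ii) shows that, away from $S$, $\hat V_j\to0$ locally uniformly and $\hat F_j$ is locally bounded. Near $\cN$, the component of $\nabla f(z)$ tangent to $\cN$ at the point nearest to $z$ is $O(f(z))$. So the tangential part of $\hat F_j$ is $O(\hat V_j)$, and $\Delta\omega\perp T_\omega\cN$. Thus $\omega$ is harmonic. In the second case $\hat V_j$ is equicontinuous away from $S$. It then tends to $0$ locally uniformly, and so does $\abs{\hat F_j}\leq C\hat V_j^{1/2}/\hat\e_j$. Then $\omega$ is a bounded harmonic function in $\R^2\setminus S$, hence a constant. This proves (i).

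In (iii), the supremum of $\hat e_j$ over $\overline{P_1(0,y'_j,0)}$ is at least $1$. By (i) we have $\frac12\abs{\nabla\omega(x)}^2\geq1$ for some $x\in\overline{D_1}$. We conclude by applying Lemma~\ref{lem:small}(i) in $Q_1(x,0,0)$.
\end{proof}

Given slices $y_j\in G_j$, we call $(x_j,s_j)$ a \emph{bubble} if the conclusion of Lemma~\ref{lem:blowup} holds with $\omega$ nonconstant. Two sequences $(x_j,s_j)$ and $(x'_j,s'_j)$ are \emph{separated} if
\[
(\vert x_j-x_j'\vert+s_j+s'_j)/\min(s_j,s_j')\to\infty ,
\]
and \emph{equivalent} if this ratio is bounded.

The next lemma says that a small regularity scale signals a nearby bubble, and that this is felt on neighboring good slices.

\begin{lem}\label{lem:propag}
\emph{(i)} Let $y_j\in G_j$ and $x_j\to0$. Along a subsequence there is a bubble $(x'_j,\lambda_j)$ such that
\[
\vert x_j'-x_j\vert\leq6\rho_j(x_j,y_j),\qquad\lambda_j\leq\rho_j(x_j,y_j),
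\]
and $\liminf\int_{D_{2\lambda_j}(x_j')}e_j(x,y_j)\,dx\geq\eta_1$.

\emph{(ii)} For every $L\geq1$ the following holds for all large $j$. If $y,y'\in G_j$, $\abs{x_0}\leq\delta_j$, $\rho_j(x_0,y')\leq s\leq\delta_j$ and $\abs{y-y'}\leq Ls$, then
\[
\int_{D_{3s}(x_0)}e_j(x,y)\,dx\geq\eta_1/2 .
\]
\end{lem}

\begin{proof}
(i) We stay in the slice $y_j$ and start from $x=x_j$. As long as there is a point $x'$ with $\abs{x'-x}\leq3\rho_j(x)$ and $\rho_j(x')<\rho_j(x)/2$, we move from $x$ to $x'$. The total displacement is at most $6\rho_j(x_j)$, which tends to $0$ by \eqref{axis}. Since $\rho_j$ is positive and continuous, we stop at some point $x'_j$. Blow up there at scale $\lambda_j=\rho_j(x'_j)$. Lemma~\ref{lem:blowup}(ii) gives $S\cap\overline{D_3}=\emptyset$, and parts (i) and (iii) of that lemma give the conclusion.

(ii) Suppose that the claim fails along a subsequence, and blow up at $(x_0,y)$ at scale $s$. If $S\cap\overline{D_2}=\emptyset$, Lemma~\ref{lem:blowup}(i) and (iii) give a contradiction. Otherwise, by Lemma~\ref{lem:blowup}(ii), there are points $x\in\overline{D_{2s}(x_0)}$ with $\rho_j(x,y)=o(s)$. Part (i) applied at these points again gives a contradiction.
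\end{proof}

We come to the necks. For $c\in\R^2$ and $\hat\xi=(x-c)/\abs{x-c}$, let
\[
J_j(c,y)=\int_{D_1}\Big(\vert(\hat\xi\cdot\nabla_x)u_j\vert^2-\vert(\hat\xi^\perp\cdot\nabla_x)u_j\vert^2\Big)(x,y)\,dx .
\]
This is the radial minus the angular energy of the slice, as seen from $c$. It is continuous in $(c,y)$, and $\abs{J_j}\leq2\theta_j$. We also set
\[
\Gamma_j(y)=\sup_{\abs x\leq\delta_j}\ \min_{\abs{c-x}\leq9\rho_j(x,y)}J_j(c,y).
\]

\begin{lem}\label{lem:neck}
Let $y_j\in G_j$. Along a subsequence there are $N\geq1$ pairwise separated bubbles, with limits $\omega_1,\dots,\omega_N$, such that $\sum_iE(\omega_i)\leq\theta$ and:
\begin{itemize}
\item[(i)] $\liminf_j\inf_{c\in\R^2}J_j(c,y_j)\geq0$;
\item[(ii)] if $\sum_iE(\omega_i)<\theta$, then $\liminf_j\Gamma_j(y_j)>0$.
\end{itemize}
\end{lem}

\begin{proof}
All functions are restricted to the slice $y_j$. We write $v=u_j(\cdot,y_j)$ and often drop the index $j$. In this proof constants may depend on the sequence.

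\textbf{Step 1.} \textit{A maximal family of bubbles.}

For separated bubbles, the rescaled copies of compact subsets of $\R^2\setminus S$ are eventually disjoint. This is clear if their scales are comparable. Otherwise it holds because the energy density cannot be bounded, at the larger scale, near the smaller bubble. So the energies of pairwise separated bubbles add up to at most $\theta$, and their number is bounded.

We may therefore pass to a subsequence with pairwise separated bubbles $(x^i,\lambda^i)$, $1\leq i\leq N$, such that no further subsequence has a bubble separated from all of them. Lemma~\ref{lem:propag}(i) shows that $N\geq1$. It also shows that
\begin{equation}\label{rhod}
\rho_j(x)\geq\frac1C\min_i\big(\vert x-x^i\vert+\lambda^i\big)\qquad\text{in }D_1 .
\end{equation}
Indeed, points at which the ratio of the two sides tends to $0$ would produce a new bubble.

\textbf{Step 2.} \textit{Bodies and necks.}

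Call \emph{nodes} the sequences $(x^i,s^{ii'})$, where $s^{ii'}=\vert x^i-x^{i'}\vert+\lambda^i+\lambda^{i'}$, together with the \emph{root} $(0,1)$. Along a subsequence, all ratios of the scales and distances involved converge in $[0,\infty]$, and Lemma~\ref{lem:blowup} applies at each node other than the root. We keep one node $a=(x^a,s^a)$ in each equivalence class. By maximality, the limit at a node is constant unless the node is equivalent to one of the bubbles.

Say that $b$ is \emph{above} $a$ if $s^a=o(s^b)$ and $\vert x^a-x^b\vert=O(s^b)$. The nodes above $a$ are totally ordered, and the lowest one is the \emph{parent} of $a$. If $b$ is the parent of $a$, then for every $i'$
\begin{equation}\label{gap}
\vert x^{i'}-x^a\vert+\lambda^{i'}\quad\text{is either}\quad O(s^a)\quad\text{or at least}\quad s^b/C .
\end{equation}
Otherwise, with $x^a=x^i$, the node $(x^i,s^{ii'})$ would lie between $a$ and $b$. In particular distinct children of $b$ are at distance at least $s^b/C$. For $R$ large and then $j$ large, $D_1$ is thus partitioned, up to null sets, into the \emph{necks}
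\[
A^a=\{Rs^a<\abs{x-x^a}<s^b/R\},\qquad b\text{ the parent of }a,
\]
and the \emph{bodies} $D_{Rs^b}(x^b)\setminus\bigcup_aD_{s^b/R}(x^a)$, where $a$ runs over the children of $b$. For the root, $D_1$ replaces $D_{Rs^b}(x^b)$.

From now on $o(1)$ denotes quantities which tend to $0$ when $j\to\infty$ and then $R\to\infty$. By \eqref{rhod} and Lemma~\ref{lem:blowup}(ii), the set $S$ of a node consists of limit positions of its children. So the convergence in Lemma~\ref{lem:blowup}(i) is uniform on each rescaled body, while $e_j\to0$ on the body of the root. The limits are weakly conformal, so the bodies contribute $o(1)$ to $J_j(c,y_j)$, uniformly in $c$. Moreover, along a subsequence,
\begin{equation}\label{split}
\theta=\sum_iE(\omega_i)+\sum_a\gamma_a,\qquad\gamma_a=\lim_{R\to\infty}\lim_{j\to\infty}\int_{A^a}e_j\,dx .
\end{equation}

In a neck it holds
\begin{equation}\label{neckbd}
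\abs{x-x^a}\leq C\rho_j(x),\qquad\sup_{A^a}\abs{x-x^a}^2e_j=o(1).
\end{equation}
The first bound follows from \eqref{rhod} and \eqref{gap}. If the second failed, there would be points $x$ with $s^a\ll\abs{x-x^a}\ll s^b$ at which $\abs{x-x^a}^2e_j$ stays away from $0$. Blow up at $x^a$ at scale $\abs{x-x^a}$. By the first bound $S\subset\{0\}$, so the limit is nonconstant. By \eqref{gap} this bubble is separated from all the others, contradicting maximality.

\textbf{Step 3.} \textit{The necks are radial.}

Take $x^a=0$. Let $\zeta$ be a radial cutoff function supported in $A^a$ and equal to $1$ outside the two extreme dyadic annuli, with $\abs x\abs{\nabla\zeta}+\abs x^2\abs{\nabla^2\zeta}\leq C$. If $\e>0$, \eqref{sliceeq} and \eqref{hess} give
\[
\Delta_xV\geq F\cdot(F+g)-C(\abs F+V)e,
\]
hence
\[
\abs F^2\leq2\Delta_xV+C(\abs g^2+e^2).
\]
The last inequality also holds if $\e=0$. Multiply it by $\zeta^2\abs x^2$ and integrate. Using \eqref{neckbd} and $H_j(y_j)\leq\delta_j$ we get
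\[
\int\zeta^2\abs x^2\abs{\Delta v}^2\leq C\int_{A^a}\big(V+\rho_j^2\abs g^2+\abs x^2e^2\big)=o(1).
\]
Let $\bar v$ be the average of $v$ on circles centered at $0$, and $w=v-\bar v$. As in \cite{SU} we test with $\zeta^2w$, which is orthogonal to radial functions:
\[
\int\zeta^2\abs{\nabla w}^2=-\int\zeta^2w\cdot\Delta v-2\int\zeta\,w\cdot(\nabla\zeta\cdot\nabla)w .
\]
By Wirtinger's inequality, $\int\zeta^2\abs w^2/\abs x^2\leq\int\zeta^2\abs{\nabla w}^2$. By \eqref{neckbd}, all integrals over the two extreme annuli are $o(1)$. It follows that
\begin{equation}\label{radial}
\int_{A^a}\abs{\nabla(v-\bar v)}^2=o(1),\qquad\int_{A^a}\abs{\nabla\bar v}^2=2\gamma_a+o(1).
\end{equation}

\textbf{Step 4.} \textit{Computation of $J_j$.}

We keep $x^a=0$ and use complex notation. For the radial map $\bar v$, the integrand of $J_j$ equals
\[
\abs{\nabla\bar v}^2\operatorname{Re}\frac{1-q}{1-\bar q},\qquad q=c/x .
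\]
Expand $1/(1-\bar q)$ in powers of $\bar q$ if $\abs q<1$, and of $1/\bar q$ if $\abs q>1$. This shows that the mean of $(1-q)/(1-\bar q)$ over a circle $\abs q=\mathrm{const}$ is $(1-\abs q^2)_+$. Returning to the original coordinates and using \eqref{radial}, we obtain uniformly in $c$
\begin{equation}\label{Jformula}
J_j(c,y_j)=\sum_a\int_{A^a}\Big(1-\frac{\abs{c-x^a}^2}{\abs{x-x^a}^2}\Big)_+\abs{\nabla\bar v}^2dx+o(1),
\end{equation}
where in each neck $\bar v$ is the circular average around $x^a$. This proves (i).

If $\sum_iE(\omega_i)<\theta$, then $\gamma_a>0$ for some $a$, by \eqref{split}. We have $x^a=x^i$ and $\lambda^i\leq s^a$ for some $i$. Since $\omega_i$ is not constant, there are points $x_j$ with $\abs{x_j-x^a}\leq C\lambda^i$ and $e_j(x_j)\geq(C\lambda^i)^{-2}$. They satisfy $\abs{x_j}\leq\delta_j$ and $\rho_j(x_j)\leq C\lambda^i$. For $\abs{c-x_j}\leq9\rho_j(x_j)$, the weight in \eqref{Jformula} is at least $1-CR^{-2}$ on $A^a$. Hence $\liminf\Gamma_j(y_j)\geq2\gamma_a$.
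\end{proof}

To combine this with Proposition~\ref{prop:poho}, we have to pass a Lipschitz graph through points chosen independently in each slice. It is essential that the constant $\beta$ below does not depend on $\eta$.

\begin{lem}\label{lem:select}
There is $\beta>0$ such that for every $\eta\in(0,1)$ the following holds for all large $j$. Let $y\mapsto x(y)\in\overline{D_{\delta_j}}$ be a Borel map on $G_j\cap B'_1$. Then there are a Borel set $Y\subset G_j\cap B_1'$ with $\abs Y\geq\beta$, and an $\eta$-Lipschitz map $c\colon\R^m\to\R^2$ supported in $B'_3$, such that $\abs c\leq2\delta_j$ and
\[
\abs{c(y)-x(y)}\leq9\rho_j(x(y),y)\qquad\text{for all }y\in Y .
\]
\end{lem}

\begin{proof}
Put $\lambda(y)=\rho_j(x(y),y)$. Let $I(y)$ be the set of $\ell\in\mathbb Z$ such that the slice $y$ has energy at least $\eta_1/2$ in
\[
D_1\cap\{2^{\ell-1}<\abs{x-x(y)}<2^{\ell+2}\}.
\]
Each point lies in at most three of these annuli. So $I(y)$ has at most $N_0=6(\theta+1)/\eta_1$ elements.

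Say that $y$ and $y'$ are \emph{in conflict} if
\[
d:=\abs{x(y)-x(y')}>\tfrac\eta4\abs{y-y'}+6\lambda(y)+6\lambda(y').
\]
Suppose this is the case, and let $2^\ell\leq d<2^{\ell+1}$. Apply Lemma~\ref{lem:propag}(ii) with $x_0=x(y')$, $s=d/6$ and $L=24/\eta$. It shows that the slice $y$ has energy at least $\eta_1/2$ in $D_{d/2}(x(y'))$. Thus $\ell\in I(y)$, and by symmetry $\ell\in I(y')$.

For each $\ell$, tile $\R^2$ by half-open squares of side $2^{\ell-1}$, and color each square by its two integer coordinates modulo $5$. Two points whose distance lies in $[2^\ell,2^{\ell+1})$ have different colors. Now draw one of the $25$ colors for each $\ell$, uniformly and independently. Let $Y$ be the set of $y\in G_j\cap B'_1$ such that, for every $\ell\in I(y)$, the point $x(y)$ has the color drawn at level $\ell$.

No two points of $Y$ are in conflict. Each $y$ belongs to $Y$ with probability at least $25^{-N_0}$. For large $j$, some outcome therefore satisfies $\abs Y\geq\beta:=25^{-N_0}\abs{B'_1}/2$.

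Define the two components of $c$ by
\[
c_\alpha(y)=\inf_{y'\in Y}\Big(x_\alpha(y')+6\lambda(y')+\tfrac\eta4\abs{y-y'}\Big),\qquad\alpha=1,2 .
\]
They are $\eta/4$-Lipschitz. Since there are no conflicts, $\abs{c_\alpha-x_\alpha}\leq6\lambda$ on $Y$. These properties persist when we truncate $c_\alpha$ to $[-\delta_j,\delta_j]$. Finally we multiply by a fixed cutoff function, supported in $B_3'$ and equal to $1$ on $B'_2$. This adds at most $C\delta_j$ to the Lipschitz constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
We claim that
\begin{equation}\label{claim}
\liminf_{j\to\infty}\ \inf_{G_j}\Gamma_j\leq0 .
\end{equation}
Granting this, choose a subsequence and $y_j\in G_j$ with $\limsup\Gamma_j(y_j)\leq0$. Lemma~\ref{lem:neck}(ii) then gives $\theta=\sum_iE(\omega_i)$, as required.

Suppose that \eqref{claim} fails. Then there is $\gamma>0$ such that $\Gamma_j>\gamma$ on $G_j$ for all large $j$. For each $y\in G_j\cap B'_1$ choose $x(y)\in\overline{D_{\delta_j}}$ such that
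\[
J_j(c,y)>\gamma\qquad\text{whenever }\abs{c-x(y)}\leq9\rho_j(x(y),y).
\]
This is an open condition on $(x(y),y)$. Taking the first admissible point of a countable dense set therefore gives a Borel map.

Fix $\eta\in(0,\eta_*)$, and let $Y_j$ and $c_j$ be given by Lemma~\ref{lem:select}. We bound $J_j(c_j(y),y)$ from below on three sets. On $Y_j$ it exceeds $\gamma$. On $G_j$ it is at least $-o(1)$ uniformly, because Lemma~\ref{lem:neck}(i) applies to every sequence of good slices. On $B_2'\setminus G_j$ it is at least $-2\theta_j$, whose integral over that set tends to $0$ by \eqref{const}. Hence
\begin{equation}\label{lower}
\liminf_{j\to\infty}\int\psi(y)J_j(c_j(y),y)\,dy\geq\beta\gamma .
\end{equation}

On the other hand, with $\xi=x-c_j(y)$ we have
\[
2\big(\vert(\hat\xi\cdot\nabla_x)u_j\vert^2-e_j\big)=\vert(\hat\xi\cdot\nabla_x)u_j\vert^2-\vert(\hat\xi^\perp\cdot\nabla_x)u_j\vert^2-\abs{\nabla_yu_j}^2-2V_j .
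\]
The last two terms tend to $0$ in $L^1(D_1\times B'_2)$, as does $\abs{\partial_tu_j}^2$. Since $c_j\to0$ uniformly, $e_j$ tends to $0$ uniformly on the part of $D_1\times B'_2$ where $\chi(\abs\xi/\eta)\neq1$. Proposition~\ref{prop:poho} thus gives
\[
\limsup_{j\to\infty}\int\psi(y)J_j(c_j(y),y)\,dy\leq C\Lambda\eta .
\]
Neither $\beta$ nor $\gamma$ depends on $\eta$. For small $\eta$ this contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}

We write $e_j=e_{\e_j}(u_j)$.

\textbf{Step 1.} \textit{Compactness.}

For $\varphi\in C_c^\infty(\Omega)$, \eqref{cons} gives
\begin{equation}\label{locen}
\frac d{dt}\int\varphi e_j=-\int\varphi\abs{\partial_tu_j}^2-\int\partial_tu_j\cdot(\nabla\varphi\cdot\nabla)u_j .
\end{equation}
Taking $\varphi$ to be a square, we deduce from \eqref{bounds} that $\partial_tu_j$ is bounded in $L^2(\Omega'\times(0,t_*))$ for every $\Omega'\Subset\Omega$. The functions $t\mapsto\int\varphi e_j$ then have uniformly bounded variation. The theorems of Rellich and Helly yield \eqref{soft} and the assertions that follow it.

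Passing to a subsequence, we also have $\abs{\partial_tu_j}^2dp\,dt\rightharpoonup\tau$, for a measure $\tau$ which is finite on each $\Omega'\times(0,t_*)$. By \eqref{morrey} and \eqref{bounds},
\begin{equation}\label{upperlim}
\mu_t(B_s(p))\leq\Lambda s^{n-2}\qquad\text{for all }s>0,\ p\in\Omega',\ t_0/2<t<t_0,
\end{equation}
where $\Lambda$ depends on $\Omega'$ and $t_0$. The same bound holds for $\mu^-_{t_0}$.

\textbf{Step 2.} \textit{The concentration set.}

Let $\Sigma$ be the set of $p\in\Omega$ such that $\limsup_j\sup_{Q_r(p,t_0)}e_j=\infty$ for all small $r$. It is relatively closed. Outside $\Sigma$, Lemma~\ref{lem:small}(ii) gives assertion (i), and shows that $\mu_{t_0}^-=\frac12\abs{\nabla u_\star(t_0)}^2dp$ there. For $p\in\Sigma$, Lemma~\ref{lem:small}(i) gives
\begin{equation}\label{lowerlim}
\int_{t_0-r^2}^{t_0}\mu_t\big(\overline{B_r(p)}\big)\,dt\geq2^{-n}\eta_0r^n\qquad\text{for all small }r .
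\end{equation}
Together with \eqref{bounds} and a covering argument, this shows that $\cH^{n-2}\llcorner\Sigma$ is locally finite. By \eqref{upperlim}, the measure $\nu=\mu_{t_0}^-\llcorner\Sigma$ is absolutely continuous with respect to it.

For $\cH^{n-2}$-almost every $p_0\in\Sigma$ we have, as $r\to0$,
\begin{equation}\label{goodpt}
r^{2-n}\int_{B_r(p_0)}\abs{\nabla u_\star(t_0)}^2\to0,\qquad r^{2-n}\tau(Q_r(p_0,t_0))\to0 .
\end{equation}
The first limit is standard. For the second, fix $a>0$ and a compact subset of $\Omega'$. By Vitali's lemma, the points of this compact set where the upper limit exceeds $a$ have $\cH^{n-2}$ measure at most $Ca^{-1}\tau(\Omega'\times(t_0-\delta,t_0))$, for every $\delta>0$. This bound tends to $0$ with $\delta$, because the time interval is open.

\textbf{Step 3.} \textit{Rectifiability.}

Fix $p_0\in\Sigma$ satisfying \eqref{goodpt}. For $t<0$ put $\mu_t^r(A)=r^{2-n}\mu_{t_0+r^2t}(p_0+rA)$, and put $\nu^r(A)=r^{2-n}\nu(p_0+rA)$. Integrating \eqref{locen} in time and using \eqref{upperlim} and \eqref{goodpt}, we find that
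\begin{equation}\label{static}
\mu_t^r-\nu^r\rightharpoonup0\qquad\text{as }r\to0,\text{ for every }t<0 .
\end{equation}
By \eqref{monot} with $t_1=t_0$, the limit
\[
\Theta=\lim_{s\downarrow0}s\int\phi^2K_s(p-p_0)\,d\mu_{t_0-s}
\]
exists and is finite.

Let $\bar\nu$ be any weak limit point of $\nu^r$. By \eqref{static}, and by \eqref{upperlim} for the Gaussian tails, we have $s\int K_s\,d\bar\nu=\Theta$ for all $s>0$. The Laplace transform is injective, so
\[
\bar\nu(B_R)=\theta(p_0)\abs{B'_R}\quad\text{for all }R>0,\qquad\text{where }\theta(p_0):=4\pi\Theta .
\]
By \eqref{lowerlim}, $\theta(p_0)>0$. Hence $\nu(B_r(p_0))/\abs{B'_r}$ converges to the positive and finite limit $\theta(p_0)$.

Preiss's theorem \cite{Pr} states that a Radon measure whose $m$-dimensional density exists and is positive and finite almost everywhere is $m$-rectifiable. Since $\theta>0$ holds $\cH^{n-2}$-almost everywhere on $\Sigma$, we conclude that $\Sigma$ is countably $(n-2)$-rectifiable and that $\nu=\theta\,\cH^{n-2}\llcorner\Sigma$. This proves (ii).

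\textbf{Step 4.} \textit{The energy identity.}

At $\cH^{n-2}$-almost every $p_0\in\Sigma$, \eqref{goodpt} holds and, after a rotation,
\[
\nu^r\rightharpoonup\theta(p_0)\,\cH^m\llcorner\{x=0\}.
\]
Take $r_i\to0$ and consider on $P_{20}$ the solutions
\[
(p,t)\mapsto u_{j_i}\big(p_0+r_ip,\ t_0+r_i^2(t-401)\big).
\]
They involve only times strictly before $t_0$. If $j_i\to\infty$ fast enough, then \eqref{upperlim}, \eqref{goodpt} and \eqref{static} show that they satisfy the assumptions of Proposition~\ref{prop:flat}, with $\theta=\theta(p_0)$. That proposition gives \eqref{identity}. Undoing the rescaling yields the times, points and scales in the statement of the theorem.\qed

\begin{thebibliography}{99}

\bibitem{A} W.~K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986), 1--28.

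\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019); arXiv:1811.01847.

\bibitem{CFW} G.~Canevari, H.~Fu and W.~Wang, Asymptotics of minimizers for Ginzburg-Landau-type functionals in high dimensions, arXiv:2605.04442.

\bibitem{CS} Y.~Chen and M.~Struwe, Existence and partial regularity results for the heat flow for harmonic maps, \emph{Math. Z.} 201 (1989), 83--103.

\bibitem{CL} A.~Contreras and X.~Lamy, Singular perturbation of manifold-valued maps with anisotropic energy, \emph{Anal. PDE} 15 (2022); arXiv:1809.05170.

\bibitem{CLR} A.~Contreras, X.~Lamy and R.~Rodiac, On the convergence of minimizers of singular perturbation functionals, \emph{Indiana Univ. Math. J.} 67 (2018); arXiv:1607.07282.

\bibitem{DT} W.~Ding and G.~Tian, Energy identity for a class of approximate harmonic maps from surfaces, \emph{Comm. Anal. Geom.} 3 (1995), 543--554.

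\bibitem{D} J.~R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.

\bibitem{J} P.~W. Jones, Lipschitz and bi-Lipschitz functions, \emph{Rev. Mat. Iberoamericana} 4 (1988), 115--121.

\bibitem{Li} X.~Li, Energy identity for Ginzburg-Landau approximation of harmonic maps, preprint, 2025.

\bibitem{L} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} 149 (1999), 785--829.

\bibitem{LR} F.-H. Lin and T.~Rivi\`ere, Energy quantization for harmonic maps, \emph{Duke Math. J.} 111 (2002), 177--193.

\bibitem{LW2} F.-H. Lin and C.~Wang, Harmonic and quasi-harmonic spheres, Part II, \emph{Comm. Anal. Geom.} 10 (2002), 341--375.

\bibitem{LW3} F.-H. Lin and C.~Wang, Harmonic and quasi-harmonic spheres, Part III. Rectifiability of the parabolic defect measure and generalized varifold flows, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 209--259.

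\bibitem{NV} A.~Naber and D.~Valtorta, Energy identity for stationary harmonic maps, arXiv:2401.02242.

\bibitem{P} T.~H. Parker, Bubble tree convergence for harmonic maps, \emph{J. Differential Geom.} 44 (1996), 595--633.

\bibitem{Pr} D.~Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987), 537--643.

\bibitem{Q} J.~Qing, On singularities of the heat flow for harmonic maps from surfaces into spheres, \emph{Comm. Anal. Geom.} 3 (1995), 297--315.

\bibitem{SU} J.~Sacks and K.~Uhlenbeck, The existence of minimal immersions of $2$-spheres, \emph{Ann. of Math.} 113 (1981), 1--24.

\bibitem{S} M.~Struwe, On the evolution of harmonic maps in higher dimensions, \emph{J. Differential Geom.} 28 (1988), 485--502.

\bibitem{W} C.~Wang, Bubble phenomena of certain Palais-Smale sequences from surfaces to general targets, \emph{Houston J. Math.} 22 (1996), 559--590.

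\end{thebibliography}

\end{document}
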